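\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[a4paper,textwidth=158mm,textheight=238mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{ques}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\quot}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Bad}{\mathcal B}
\newcommand{\wU}{\widetilde U}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frk}{\mathfrak k}
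\newcommand{\frp}{\mathfrak p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}

\title[Rigidity of domains with few corners]{Rigidity of bounded domains with few corners and finite-volume quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded pseudoconvex domain in $\C^n$ with a quotient of finite K\"ahler--Einstein volume is biholomorphic to a bounded symmetric domain whenever the non-flat part of its boundary, counted scale by scale, has dimension less than $2n-1$. For a convex domain this dimension is at most $2n-2$, so the result extends the theorem of Kuai, Liu and Wu. The bound $2n-1$ cannot be raised. The domain is not assumed to be contractible or uniformly squeezing, and its boundary need not be a graph near any point.
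\end{abstract}
\maketitle

\section{Introduction}

A bounded domain with a compact quotient is a ball if its boundary is $C^2$, by Wong~\cite{Won77} and Rosay~\cite{Ros79}, and is symmetric if it is convex, by Frankel~\cite{Fra89}. Both theorems are now known for quotients of finite volume. Zimmer~\cite{Zim21} treated $C^2$ boundaries, Kuai, Liu and Wu~\cite[Theorem~1]{KLW26} treated all bounded convex domains, and Pu and Wang~\cite{PW26} then treated piecewise $C^2$ boundaries. For compact quotients, the preprint~\cite{OAI26} proves symmetry of semialgebraic bounded domains. The boundaries in these results share one feature: at a small scale they are nearly flat, except near a set of lower dimension. We show that this feature alone forces symmetry.

Let $U\subset\C^n$ be a bounded domain. For $\zeta\in\partial U$ and $r>0$, consider the bilateral flatness number of David and Semmes~\cite{DS93},
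\[
 \beta(\zeta,r)=\frac1r\inf_P\max\Bigl\{\sup_{\partial U\cap B(\zeta,r)}\dist(\cdot,P),\
 \sup_{P\cap B(\zeta,r)}\dist(\cdot,\partial U)\Bigr\},
\]
where $P$ runs over the real affine hyperplanes. Let $N_\eps(r)$ be the least number of balls of radius $r$ that cover $\{\zeta:\beta(\zeta,r)>\eps\}$. We call
\[
 \cdim\partial U=\sup_{\eps>0}\ \limsup_{r\to0}\frac{\log^+N_\eps(r)}{\log(1/r)}
\]
the \emph{corner dimension} of the boundary.

\begin{mainthm}\label{thm:main}
Let $U\subset\C^n$ be a bounded pseudoconvex domain with a finite-volume quotient. If $\cdim\partial U<2n-1$, then $U$ is biholomorphic to a bounded symmetric domain.
\end{mainthm}

As in~\cite{KLW26}, a \emph{finite-volume quotient} is an orbifold $\Gamma\quot U$ of finite K\"ahler--Einstein volume, where $\Gamma<\Aut(U)$ is discrete and may have torsion. Pseudoconvexity is exactly the condition under which the complete K\"ahler--Einstein metric exists~\cite{CY80,MY83}.

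\begin{maincor}\label{cor:classes}
A bounded pseudoconvex domain $U$ with a finite-volume quotient is biholomorphic to a bounded symmetric domain in each of the following cases.
\begin{enumerate}
\item The boundary is locally the graph of a Lipschitz function $f$ which satisfies
$\int|\nabla f(x+h)-\nabla f(x)|\,dx\le C|h|^a$ for some $a\in(0,1]$.
\item The boundary is asymptotically flat, that is, $\sup_\zeta\beta(\zeta,r)\to0$ as $r\to0$.
\item The domain is subanalytic.
\end{enumerate}
\end{maincor}

Convex domains and the piecewise $C^2$ domains of~\cite{PW26} belong to the first class with $a=1$. In particular, we obtain a new proof of~\cite[Theorem~1]{KLW26}. The second class allows boundaries that are not rectifiable. The number $2n-1$ in Theorem~\ref{thm:main} is optimal.

\begin{mainthm}\label{thm:sharp}
For every $n\ge1$ and $s>2n-1$, there is a bounded pseudoconvex domain $U\subset\C^n$ with a compact quotient and $\cdim\partial U\le s$ that is not biholomorphic to a bounded symmetric domain.
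\end{mainthm}

\begin{rem*}
Teichm\"uller spaces of dimension $n\ge2$, and two-dimensional Bers--Griffiths domains other than the bidisk, have finite-volume quotients and discrete automorphism groups; see \cite[\S1 and Theorem~3]{KLW26}. By Theorem~\ref{thm:main}, every bounded realization of one of these spaces has corner dimension at least $2n-1$.
\end{rem*}

The examples in Theorem~\ref{thm:sharp} come from Kleinian groups and are not simply connected. Our results do not decide the borderline case $\cdim\partial U=2n-1$, and so they do not cover every Lipschitz boundary.

\begin{ques}
Does Theorem~\ref{thm:main} hold when $\cdim\partial U=2n-1$ and the quotient is noncompact?
\end{ques}

\subsection*{Methods}
The proofs in~\cite{Zim21,KLW26,PW26} find a special boundary point at which an orbit accumulates. Our hypothesis says nothing about any particular point, so we work with an integral instead. Let $\delta$ be the distance to the boundary. For some $p>1$, the hypothesis makes $\delta^{-p}$ integrable over the points from which the boundary does not look flat.

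At flat points we rescale translations, an idea that goes back to Frankel~\cite{Fra89}. The limit is a vector field whose flow is defined for all times in a half-plane. We show that such fields generate a symmetric factor, so that $U=S\times Y$. This takes the place of the splitting theorems of Nadel and Frankel~\cite{Nad90,Fra95}, which need a compact quotient, and of \cite[Theorem~2]{KLW26}, which needs contractibility and uniform squeezing.

Suppose that $Y$ is not a point. Since no such field moves $Y$, the integral of $\delta^{-p}$ over the thick part, suitably weighted along $S$, is controlled by the non-flat points and is finite. A Monge--Amp\`ere envelope carries this finiteness into the ends of the quotient, at the cost of an arbitrarily small power of a plurisubharmonic weight. A random walk near the flat part of the boundary shows that the resulting integral must diverge.

\subsection*{Plan of the paper}
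Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:thin} proves the maximum principle that controls the ends, and Section~\ref{sec:factor} constructs the factor $S$. Flows are produced in Section~\ref{sec:flows} and used in Section~\ref{sec:thick} to estimate the thick part. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}, and Corollary~\ref{cor:classes} and Theorem~\ref{thm:sharp} in Section~\ref{sec:examples}.

\section{Notation and preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:proof}, $U\subset\C^n$ is a pseudoconvex domain of diameter less than $1/2$, and $M=\Gamma\quot U$ has finite volume. We write $dm$ for Lebesgue measure and $\delta=\dist(\cdot,\C^n\setminus U)$, so that $-\log\delta$ is plurisubharmonic on $U$. The coordinates of $\C^n$ serve as local coordinates on the universal cover $\wU$. The lifts of the elements of $\Gamma$ form a discrete group $\widetilde\Gamma$ with $\widetilde\Gamma\quot\wU=M$.

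Plurisubharmonic functions are not identically $-\infty$. We use their standard compactness properties~\cite[\S3.2]{Hor94}. A sequence that is locally bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging almost everywhere and in $W^{1,1}_{\rm loc}$. If the limit lies below a continuous function, then on compact sets the terms eventually do so up to any positive error (Hartogs' lemma).

\subsection{The K\"ahler--Einstein metric}

Write the volume form of the complete K\"ahler--Einstein metric as $dV=e^\phi dm$, and normalize the K\"ahler form by $\omega=\ddb\phi$. Put $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. We call $\psi$ \emph{$\omega$-psh} if $\psi+\phi$ is plurisubharmonic. By the Schwarz lemma for volume forms~\cite{Yau78,MY83}, holomorphic self-maps of $U$ or $\wU$ do not increase $dV$. The automorphism groups of both manifolds act isometrically and properly. Moreover,
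\begin{equation}\label{eq:my}
 c\,\delta^{-2}|\log\delta|^{-2}\le e^\phi\le C\delta^{-2n}.
\end{equation}
The lower bound is due to Mok and Yau~\cite{MY83}, and the upper bound follows by comparison with an inscribed ball. For $1<p<2$, set
\[
 W=\delta^{-p}e^{-\phi}.
\]
This function is continuous and \emph{bounded}, $\log W$ is $\omega$-psh, and $W\,dV=\delta^{-p}dm$.

Since $M$ is complete, there are smooth $\Gamma$-invariant functions $0\le\eta\le1$, compactly supported in $M$, which exhaust $M$ and satisfy $\sup|d\eta|\to0$. We call them \emph{cutoffs}.

\subsection{Invariant families of holomorphic functions}

\begin{lemma}\label{lem:family}
Let $\mathcal I$ be a uniformly bounded family of holomorphic functions on $U$, closed under locally uniform limits and invariant under a finite-index subgroup of $\Gamma$. If $\mathcal I$ contains no nonzero constant, then $\mathcal I\subset\{0\}$.
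\end{lemma}

\begin{proof}
The function $\max_{f\in\mathcal I}|f|^2$ is bounded, locally Lipschitz and plurisubharmonic. It descends to a complete orbifold of finite volume, so it is constant \cite[Lemmas~2.1 and~2.2]{KLW26}. A member of $\mathcal I$ that realizes the maximum at one point is constant by the maximum principle, and hence zero.
\end{proof}

\subsection{Flat points}

For $0<\eps<1$, call $z\in U$ \emph{$\eps$-flat} if there is a unit vector $\nu$ such that
\[
 |\delta(z+v)-\delta(z)-\langle v,\nu\rangle|\le\eps\delta(z)
 \quad\text{whenever } |v|\le\delta(z)/\eps,\ \ \langle v,\nu\rangle\ge-\delta(z).
\]
Here $\langle\cdot,\cdot\rangle$ is the real inner product. Since $\delta$ decreases at unit rate toward a nearest boundary point, this implies
\begin{equation}\label{eq:gradient}
 |\nabla\delta-\nu|\le C\sqrt\eps
\end{equation}
at every point of $B(z,\delta(z)/2)$ where $\delta$ is differentiable. Let $\Bad_\eps\subset U$ be the set of points that are not $\eps$-flat.

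\begin{lemma}\label{lem:bad}
If $\cdim\partial U<2n-p$, then
\begin{equation}\label{eq:hyp}
 \int_{\Bad_\eps}\delta^{-p}\,dm<\infty\qquad\text{for every }\eps.
\end{equation}
\end{lemma}

\begin{proof}
Let $r\le\delta(z)<2r$, let $\zeta$ be a nearest boundary point, and put $R=10r/\eps$. Suppose that $\beta(\zeta,R)<\eps'$, with approximating hyperplane $P$. On $B(z,\delta(z)/\eps)$, the distances to $\partial U$ and to $P$ differ by at most $\eps'R$. The points of this ball that lie on the side of $z$, at distance more than $\eps'R$ from $P$, form a convex set missing $\partial U$, so they belong to $U$. Hence $z$ is $\eps$-flat if $\eps'$ is a small multiple of $\eps^2$. It follows that
\[
 m\bigl(\Bad_\eps\cap\{r\le\delta<2r\}\bigr)\le C_\eps r^{2n}N_{\eps'/2}(R).
\]
Multiply by $r^{-p}$ and sum over dyadic $r$.
\end{proof}

\section{A maximum principle for the thin part}\label{sec:thin}

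We have no bound on the sectional curvature or the injectivity radius in the ends of $M$. The following statement uses only that the ends have small volume.

\begin{proposition}\label{prop:thin}
For every $A>0$ there are a compact set $Q\subset U$ and a $\Gamma$-invariant $\omega$-psh function $\psi\le0$ with the following property. If $v$ is continuous and bounded above on $U$, and $\Delta v\ge-A$ weakly, then
\[
 v\le\sup_{\Gamma Q}v-\psi\qquad\text{almost everywhere}.
\]
\end{proposition}

Write $\omega_\psi=\omega+\ddb\psi$. Products of such currents are understood in the sense of Bedford and Taylor~\cite{BT82}.

\begin{lemma}\label{lem:mass}
If $\psi$ is bounded, $\Gamma$-invariant and $\omega$-psh, then $\int_M\omega_\psi^n=\int_M\omega^n$.
\end{lemma}

\begin{proof}
Assume $0\le\psi\le B$, and put $I=\int_M\omega^n$ and $T=\omega_\psi^k\wedge\omega^{n-1-k}$. By induction on $k$, suppose that $\int_M\omega\wedge T=I$. Take a cutoff with $i\partial\eta\wedge\bar\partial\eta\le\eps^2\omega$, and let $\mathcal E=\int_M\eta^2\,i\partial\psi\wedge\bar\partial\psi\wedge T$. Integration by parts, the inequality $\ddb\psi\ge-\omega$, and Cauchy--Schwarz give
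\[
 \mathcal E\le BI+2B\eps\sqrt{I\mathcal E},\qquad
 \Bigl|\int_M\eta^2\,\ddb\psi\wedge T\Bigr|\le2\eps\sqrt{I\mathcal E}.
\]
The first inequality bounds $\mathcal E$. The second then gives $\int_M\omega_\psi\wedge T=I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Choose a compact set $Q_0\subset U$ such that the complement of its image in $M$ has volume less than $(1+A/n)^{-n}\Vol(M)$. Let $Q$ be a compact neighborhood of $Q_0$.

For $N>0$, consider the continuous functions $v\le N$ with $\Delta v\ge-A$ on $U$ and $v\le0$ on $\Gamma Q$. Let $v_N$ be their regularized supremum. It is invariant, vanishes in the interior of $Q$, and satisfies $0\le v_N\le N$ and $\Delta v_N\ge-A$. As the Ricci curvature is bounded below, $U$ is stochastically complete. Hence the heat regularization $f=e^{t\Delta}v_N+At$ is smooth, bounded and invariant, with $f\ge v_N$ and $\Delta f\ge-A$. Fix $t>0$ so small that $f\le1$ on $Q_0$.

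Let $\psi_N$ be the largest $\omega$-psh function below $-f$. It is bounded and invariant. By balayage~\cite{BT82}, its Monge--Amp\`ere measure is carried by the contact set $\{\psi_N=-f\}$. On this set $\omega_{-f}\ge0$, and
\begin{equation}\label{eq:contact}
 \omega_{\psi_N}^n\le\omega_{-f}^n\le(1+A/n)^n\omega^n.
\end{equation}
The second inequality holds because $\omega_{-f}$ has trace at most $n+A$. The first is the usual bound for envelopes; compare~\cite{BD12}. Indeed, locally bounded plurisubharmonic functions $u_1\le u_2$ satisfy $(\ddb u_1)^n\le(\ddb u_2)^n$ on $\{u_1=u_2\}$ \cite[Chapter~3]{GZ17}. Near a contact point, apply this to $\phi+\psi_N+\eps|z|^2$ and $\phi-f+\eps|z|^2$, and then let $\eps\to0$.

By \eqref{eq:contact}, Lemma~\ref{lem:mass} and the choice of $Q_0$, the contact set meets $Q_0$. Thus $\sup_{Q_0}\psi_N\ge-1$, while $\psi_N\le-v_N\le0$. Along a sequence $N\to\infty$, the functions $\psi_N$ converge almost everywhere to an invariant $\omega$-psh function $\psi\le0$. For $v$ as in the statement and all large $N$, we have $v-\sup_{\Gamma Q}v\le v_N\le-\psi_N$.
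\end{proof}

\section{Positive vector fields and the symmetric factor}\label{sec:factor}

Let $\mathcal X$ be $U$ or $\wU$. Call a holomorphic vector field $Z$ on $\mathcal X$ \emph{positive} if its complex-time flow $\exp(tZ)$ is defined on a neighborhood of $\mathcal X\times\{\Im t\ge0\}$. The maps $\exp(tZ)$ are then injective for $\Im t\ge0$, and are automorphisms for real $t$. Let $\frh(\mathcal X)$ be the real span of the positive fields. It is invariant under $\Aut(\mathcal X)$, so it is an ideal in the Lie algebra of that group.

\subsection{Semisimplicity and descent}

\begin{lemma}\label{lem:abelian}
No nonzero abelian subalgebra $\mathfrak a\subset\frh(\mathcal X)$ is invariant under a discrete group $\Gamma'<\Aut(\mathcal X)$ with finite-volume quotient.
\end{lemma}

\begin{proof}
For a complete field $Z$, the divergence $w=\sum\partial_iZ^i+Z\phi$ satisfies
\[
 \partial_{\bar j}w=g_{i\bar j}Z^i,\qquad\Delta w=w.
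\]
The real flow preserves $dV$, so $w=iu$ with $u$ real, and $|Z|=|\bar\partial u|$. If $Z$ is positive, the Schwarz lemma gives $u\ge0$. The Cheng--Yau gradient estimate~\cite{CY75} then gives $|\nabla u|\le Cu$. Thus every element of $\frh(\mathcal X)$ grows at most exponentially in the distance $d$ from a base point.

Let $Z_1,\dots,Z_k$ be a basis of $\mathfrak a$. We claim that $\sigma=Z_1\wedge\dots\wedge Z_k$ is not identically zero. Choose $x$ where the real span of the $Z_i(x)$ has maximal dimension, so that the orbits foliate a neighborhood of $x$. If $Z\in\mathfrak a$ vanishes at $x$, its flow preserves each $Z_i(x)$ and each nearby leaf. Its differential at $x$ is then unipotent and orthogonal, so $Z=0$. Thus the $Z_i(x)$ are independent over $\R$. The real flow of $Z_i$ preserves the divergence of $Z_j$, which says that the Hermitian product of $Z_i$ and $Z_j$ is real. Hence they are independent over $\C$.

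Put $f=\log|\sigma|$. Bochner's formula gives $\Delta f\ge k/2$, and each element of $\Gamma'$ changes $f$ by an additive constant. For large $C$, the function $f_0(x)=\sup_y(f(y)-Cd(x,y))$ is finite and $C$-Lipschitz, and $f-f_0\le0$ is invariant. Let $v=e^{\eps f}$ and $\xi=\eta e^{-\eps f_0}$, where $\eta$ is a cutoff for $\Gamma'\quot\mathcal X$. Integrating by parts on this quotient, we find
\[
 \frac{k\eps}2\int\xi^2v^2\le\int\xi^2v\,\Delta v\le\int v^2|\partial\xi|^2
 \le2\int|\partial\eta|^2+C'\eps^2\int\xi^2v^2.
\]
For small $\eps$ the last term can be absorbed. Since $\int|\partial\eta|^2\to0$, we get $v=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:descent}
The algebra $\frh(U)$ is semisimple. If the deck transformations multiply a positive field on $\wU$ by positive constants, then that field descends to a positive field on $U$.
\end{corollary}

\begin{proof}
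A nonzero radical would contain a nonzero characteristic abelian ideal. For the second assertion, let $\frh_\chi\subset\frh(\wU)$ be the eigenspace of a positive character $\chi$ of the deck group. Only finitely many of these spaces are nonzero, and $\widetilde\Gamma$ permutes them. Suppose that $\chi\ne1$ occurs, and let $k$ be maximal with $\frh_{\chi^k}\ne0$. This space is abelian and is preserved by a finite-index subgroup of $\widetilde\Gamma$, contrary to Lemma~\ref{lem:abelian}.
\end{proof}

\subsection{The product decomposition}

Let $H<\Aut(U)$ be the connected subgroup with Lie algebra $\frh=\frh(U)$.

\begin{theorem}\label{thm:factor}
There is a holomorphic and isometric splitting $U=S\times Y$, where $S$ is a bounded symmetric domain and $Y$ is a complete K\"ahler--Einstein manifold. Either factor may be a point. The group $H$ acts transitively on $S$ and trivially on $Y$, and $\Gamma$ acts by product maps.
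\end{theorem}

\begin{proof}
We may assume $\frh\ne0$. A finite-index subgroup $\Gamma'<\Gamma$ acts on $\frh$ by inner automorphisms. Each of its elements is thus the product of an element of $H$ and an automorphism that commutes with $H$.

\smallskip
\underline{The center.}
If $a\in H$ is central, the family $\{f\circ a-f:\|f\|_\infty\le1\}$, with $f$ holomorphic, is closed and $\Gamma'$-invariant. It contains no nonzero constant, as one sees by iterating $a$. Lemma~\ref{lem:family} gives $a=1$. So $H$ is the adjoint group of $\frh$, and is therefore closed in $\Aut(U)$. Let $K<H$ be a maximal compact subgroup, with Cartan decomposition $\frh=\frk\oplus\frp$.

\smallskip
\underline{An invariant cone.}
The group $H$ acts unitarily on the space of $L^2$ holomorphic $n$-forms. Write $\exp(tZ)^*=e^{itA_Z}$, and let $\mathcal C=\{Z\in\frh:A_Z\ge0\}$. This is a closed invariant convex cone, of the kind studied in~\cite{Vin80}. It contains no line because the representation is faithful. If $Z$ is positive, then $\exp(tZ)^*$ extends to a holomorphic family of contractions for $\Im t>0$, so $Z\in\mathcal C$. Hence $\mathcal C$ has nonempty interior.

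Averaging over $K$ gives an interior point $Z_0$ in the center of $\frk$. After perturbing and rescaling it, we may assume $\exp(2\pi Z_0)=1$. The component of $Z_0$ in each noncompact simple ideal is nonzero. Otherwise $Z_0\pm N\in\mathcal C$ for a small nilpotent $N\ne0$ in that ideal, and dilating $N$ by conjugation would put $\R N$ in $\mathcal C$.

Say that $f$ has \emph{weight} $k$ if $f\circ\exp(tZ_0)=e^{ikt}f$. Let $T<K$ be any maximal torus, with Lie algebra $\mathfrak t\ni Z_0$. Let $f\ne0$ be a bounded holomorphic $T$-eigenfunction with character $e^{i\lambda}$, and let $\Omega\ne0$ be an $L^2$ eigenform with character $e^{i\lambda_0}$. The forms $f^N\Omega$ show that $N\lambda+\lambda_0\ge0$ on $\mathcal C\cap\mathfrak t$ for all $N$. Thus $\lambda(Z_0)>0$ unless $\lambda=0$. Consequently, bounded holomorphic functions have no components of negative weight, and those of weight zero are $K$-invariant.

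\smallskip
\underline{An injective averaging map.}
Let $\mathsf Af$ be the component of $f$ of weight zero. The operator $\mathsf A$ is multiplicative on bounded holomorphic functions. For such a function put
\[
 \hat f(h,x)=\mathsf A(f\circ h)(x),\qquad h\in H,\ x\in U.
\]
Split $\frp_\C=\frp^+\oplus\frp^-$ into the derivations that raise and that lower weights. The function $\hat f$ is right $K$-invariant in $h$. Its derivative along the left-invariant field $\xi\in\frp^+$ is $\mathsf A(\xi(f\circ h))=0$. So $\hat f(\cdot,x)$ is holomorphic on $H/K$, for the Hermitian symmetric structure with antiholomorphic tangent space $\frp^+$. Let $d$ be the complex dimension of $H/K$.

The map $f\mapsto\hat f$ is a ring homomorphism. The unit ball of its kernel is closed and $\Gamma'$-invariant, so the map is injective by Lemma~\ref{lem:family}. If $f$ has weight zero, all iterated $\frp^-$-derivatives of $\hat f$ vanish at $h=1$, and hence $\hat f(h,x)=f(x)$. Injectivity gives $f\circ h=f$ for every $h$. The bounded holomorphic functions of weight zero therefore form the ring $\mathcal R$ of bounded $H$-invariant holomorphic functions.

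\smallskip
\underline{The orbits.}
In Harish-Chandra coordinates on $H/K$ \cite[Chapter~VIII]{Hel01}, the circle $\exp(tZ_0)$ acts linearly, with nonzero weights of one sign. So if $f$ has a pure weight, then $\hat f$ is a polynomial in $d$ variables over the integral domain $\mathcal R$. Any $d+1$ such functions thus satisfy a nontrivial polynomial relation $P(f_0,\dots,f_d)=0$ over $\mathcal R$. Take $P$ of least degree, so that some $\partial_iP(f_0,\dots,f_d)$ is not identically zero. Differentiating the relation along $\xi_0,\dots,\xi_d\in\frh$ gives $\det(\xi_jf_i)=0$. By Fourier expansion this identity holds for all bounded holomorphic $f_i$, and in particular for coordinate functions.

The values of $\frh$ at any point therefore span a complex space of dimension at most $d$. Stabilizers are compact, so every orbit has real dimension at least $2d$. It follows that all orbits are complex submanifolds, and all stabilizers are conjugate to $K$.

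\smallskip
\underline{The product.}
We finish as in~\cite[\S\S5.3--5.4]{KLW26}. Let $Y=U^K$, a closed complex submanifold. The action is proper with a single orbit type, and $N_H(K)=K$. By the slice theorem, $(hK,y)\mapsto hy$ is a diffeomorphism $H/K\times Y\to U$. There are only finitely many invariant complex structures on $H/K$, and $Y$ is connected, so all orbits induce the same one. It makes $H/K$ a bounded symmetric domain $S$, and the diffeomorphism is biholomorphic. Along $Y$, the group $K$ fixes $TY$ and has no fixed vector in $TS$. So the factors are orthogonal, and $d\omega=0$ makes the metric a product. Finally, $\Gamma$ normalizes $H$, so it permutes the orbits of $H$ and the fixed sets of its maximal compact subgroups.
\end{proof}

\section{Complete holomorphic flows from flat points}\label{sec:flows}

Without convexity, affine rescalings of $U$ need not converge. We rescale translations by a power of the Jacobian instead. For a holomorphic self-map $T$, write $T^*dV=\Jac T\,dV$.

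\begin{proposition}\label{prop:flow}
Let $g_j\in\Aut(U)$ and $c_j>0$. Suppose that the functions $c_jW\circ g_j$ are locally uniformly bounded and converge almost everywhere to $W_\infty>0$. Suppose also that, for every $\eps$, the indicator of $g_j^{-1}\Bad_\eps$ tends to zero locally in measure. Then there are a positive field $Z\ne0$ on $U$ and a function $\rho>0$ on $\wU$, finite almost everywhere, such that the maps $T_\tau=\exp(i\tau Z)$, $\tau>0$, satisfy
\begin{equation}\label{eq:growth}
 (W_\infty\circ T_\tau)\Jac T_\tau=\Bigl(\frac\rho{\rho+\tau}\Bigr)^pW_\infty
 \qquad\text{almost everywhere on }\wU.
\end{equation}
\end{proposition}

\subsection{Pseudoconvex families of half-planes}

The inversion $t\mapsto1/t$ takes the half-plane $\{\Re(at)\ge1\}$, together with $\infty$, onto the closed disk with diameter $[0,a]$. The support function of this disk is $\Theta_a/2$, where
\[
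 \Theta_a(\lambda)=|\lambda a|+\Re(\lambda a).
\]

\begin{lemma}\label{lem:phase}
Let $a$ be locally bounded and measurable on $\wU$, and suppose that $\Theta_{a(x)}(\lambda)$ agrees almost everywhere with a plurisubharmonic function of $(x,\lambda)$. Suppose that $|a|\ge|V|$ for a holomorphic map $V\not\equiv0$ to $\C^n$. Then $a=\alpha/\rho$ almost everywhere, where $\alpha$ is holomorphic and $\rho$ is positive and plurisuperharmonic.
\end{lemma}

\begin{proof}
For almost every $x$ the agreement holds for all $\lambda$, since both sides are subharmonic in $\lambda$. Every point is a Lebesgue point of a locally bounded plurisubharmonic function, and $a$ is a linear combination of $\Theta_a(\pm1)$ and $\Theta_a(\pm i)$. After a change on a null set, every point is therefore a Lebesgue point of $a$, and both hypotheses hold everywhere.

We first work on $\{V\ne0\}$. The function $\Theta_{a(x)}(-\overline{a(x_0)})$ is nonnegative, upper semicontinuous and zero at $x_0$. Hence $\theta=\arg a$ is continuous. Restrict to a small complex disk, centered at $0$, on which $\theta$ oscillates by less than $1/4$. For $\eps<1/4$, choose a polynomial $f$ with $|\theta+\Im f|\le\eps$ on the boundary circle. There $|\Im(f-f(0))|\le1$, so the mean of $|e^f|$ over the circle is at most $2|e^{f(0)}|$. The function
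\[
 \Theta_a(-e^f)=|a||e^f|\bigl(1-\cos(\theta+\Im f)\bigr)
\]
is subharmonic, so $|\theta(0)+\Im f(0)|\le C\eps$. Thus $\theta$ has the mean value property on small disks and is pluriharmonic.

Locally we can now write $a=\alpha b$, with $\alpha$ holomorphic and $b>0$. Substituting $\lambda=\mu^2/\alpha$ shows that $b(x)(\Re\mu)^2$ is plurisubharmonic. This property survives mollification in $x$. For smooth $b$, the Levi determinant gives $b\,b_{z\bar z}\ge2|b_z|^2$ in each direction $z$, which says that $1/b$ is plurisuperharmonic. Hence $\rho=1/b$ is plurisuperharmonic in general, and
\[
 \ddb\log|a|\ge i\partial\log\rho\wedge\bar\partial\log\rho .
\]

The local functions $\rho$ are unique up to constant factors, so $d\log\rho$ is a closed form on all of $\{V\ne0\}$. Since $\log|a|$ extends plurisubharmonically to $\wU$, the last inequality puts this form in $L^2_{\rm loc}(\wU)$. A proper analytic subset has zero $W^{1,2}$-capacity, so the form is closed on $\wU$, and hence exact. We may thus choose $\rho$ and $\alpha$ globally on $\{V\ne0\}$. The negative plurisubharmonic function $-\rho$ extends to $\wU$. Then $\alpha=a\rho$ lies in $L^2_{\rm loc}$, so it extends holomorphically.
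\end{proof}

\subsection{Rescaling translations}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We regard $g_j$ as a map $\wU\to U$ and pass to subsequences freely.

\smallskip
\underline{A nonzero limit.}
Choose holomorphic functions $k_j$ on $\wU$ with $|k_j|^p=c_j|\det Dg_j|^2$. The plurisubharmonic functions
\[
 u_j=\log|k_j|-\log\delta\circ g_j=p^{-1}\bigl(\log(c_jW\circ g_j)+\phi\bigr)
\]
are locally uniformly bounded above. They converge almost everywhere and in $W^{1,1}_{\rm loc}$ to a function $u$ with $e^{pu}dm=W_\infty dV$. For a unit vector $\mathbf e\in\C^n$, put
\[
 F_j^t(x)=g_j^{-1}\bigl(g_j(x)+tk_j(x)\mathbf e\bigr),\qquad
 V_j=\partial_tF_j^t|_{t=0}=k_j(Dg_j)^{-1}\mathbf e.
\]
These maps take values in $U$ and are defined at least for $|t|<e^{-u_j(x)}$. By Montel's theorem, $F_j^t\to F^t$ near $\wU\times\{0\}$ and $V_j\to V$. For small $t$, we lift them to maps close to the identity on compact subsets of $\wU$. The Euclidean divergence satisfies $\dv_0V_j=(1-p/2)V_j\log k_j$. Since $p\ne2$,
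\begin{equation}\label{eq:div}
 V_j\log k_j\longrightarrow b:=\tfrac2{2-p}\dv_0V\qquad\text{locally uniformly}.
\end{equation}
With $\partial_{\mathbf e}$ the complex directional derivative, define
\[
 a_j=-2k_j\,\frac{\partial_{\mathbf e}\delta}\delta\circ g_j=2V_ju_j-V_j\log k_j .
\]
Then $a_j\to a=2Vu-b$ almost everywhere. As $\mathbf e$ runs through an orthonormal basis, the functions $|a_j|^2$ sum to $e^{2u_j}$. So $a$ is nonzero for some $\mathbf e$, which we now fix. It follows that $V\not\equiv0$.

We may assume that, for almost every $x$, the point $g_j(x)$ is $\eps_j$-flat with $\eps_j\to0$. By \eqref{eq:gradient}, for almost every $x$,
\begin{equation}\label{eq:flat}
 \frac{\delta(g_j(x)+tk_j(x)\mathbf e)}{|k_j(x)|}\longrightarrow e^{-u(x)}\bigl(1-\Re(a(x)t)\bigr),
\end{equation}
locally uniformly on $\{\Re(a(x)t)<1\}$. In particular, $F_j^t(x)$ is eventually defined on each disk $|t|\le r$ with $r|a(x)|<1$. Cauchy's estimate gives $|V|\le|a|$ in the Euclidean norm.

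\smallskip
\underline{Correcting the phase.}
Over a relatively compact coordinate ball, take $\sigma>0$ with $\sigma e^{u_j}\le1/2$ for all $j$. The set of $(x,t)$ with $\delta(g_j(x)+tk_j(x)\mathbf e)>\sigma|k_j(x)|$ is pseudoconvex. Let $\mathcal K_j(x)$ consist of $0$ and the numbers $1/t$ for which this inequality fails. These compact sets are uniformly bounded. Their support functions
\[
 h_j(x,\lambda)=\max_{w\in\mathcal K_j(x)}\Re(\lambda w)
\]
are plurisubharmonic, as in the theory of analytic multifunctions~\cite{Slo81}. Indeed, $-\log\dist(w,\mathcal K_j(x))$ is plurisubharmonic for $w\notin\mathcal K_j(x)$ by Hartogs' theorem, and $h_j$ is the locally uniform limit of $s^{-1}\max_{w\in\mathcal K_j(x)}(-\log|1-s\lambda w|)$ as $s\downarrow0$. By \eqref{eq:flat},
\begin{equation}\label{eq:support}
 h_j\longrightarrow\frac{\Theta_a}{2(1-\sigma e^u)}\le\Theta_a\qquad\text{almost everywhere}.
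\end{equation}
Letting $\sigma\downarrow0$, we see that Lemma~\ref{lem:phase} applies. Write $a=\alpha/\rho$. The field $X=V/\alpha$ satisfies $|X|\le1/\rho$, so it is holomorphic on $\wU$.

\smallskip
\underline{The local flow.}
For small $t$ put $\kappa_j=(k_j\circ F_j^t)/k_j$. Then
\[
 \partial_tF_j^t=V_j(F_j^t)/\kappa_j,\qquad\partial_t\kappa_j=(V_j\log k_j)\circ F_j^t.
\]
By \eqref{eq:div}, $\kappa_j$ converges to a holomorphic function $\kappa(x,t)$ with $\kappa=1$ and $\partial_t\kappa=b$ at $t=0$. Since $F_j^t$ converges to a local biholomorphism, $a_j\circ F_j^t\to a\circ F^t$ and $u_j\circ F_j^t\to u\circ F^t$ in measure. Computing the same limits from \eqref{eq:gradient} and \eqref{eq:flat} gives, almost everywhere,
\begin{equation}\label{eq:transport}
 a\circ F^t=\frac{\kappa a}{1-\Re(at)},\qquad e^{u\circ F^t}=\frac{|\kappa|e^u}{1-\Re(at)}.
\end{equation}
The first identity reads
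\[
 \frac{\kappa\alpha}{\alpha\circ F^t}=\frac{\rho-\Re(\alpha t)}{\rho\circ F^t}.
\]
The left side is meromorphic and the right side is real, so both equal $1$. It follows that
\begin{equation}\label{eq:local}
 F^t(x)=\exp(t\alpha(x)X)x,\qquad b=V\log\alpha,\qquad\rho\circ\exp(tX)=\rho-\Re t
\end{equation}
on $\{\alpha\ne0\}$, for small $t$. With \eqref{eq:div} we get $\dv_0X=-\frac p2X\log\alpha$. Hence the local flow of $X$ preserves the set $\{\alpha\ne0\}$ and the measure $|\alpha|^pdm$. By \eqref{eq:transport} it also preserves $e^u/|a|$, and so it preserves
\begin{equation}\label{eq:measure}
 (e^u/|a|)^p|\alpha|^p\,dm=\rho^pW_\infty\,dV.
\end{equation}

\smallskip
\underline{Completeness.}
Let $\mathcal D=\{(x,t):\Re t<\rho(x)/2\}$, a simply connected domain in $\wU\times\C$, and let $\mathcal D^*=\mathcal D\cap\{\alpha\ne0\}$. On an open set where $\rho$ exceeds a constant $\rho_0>0$, apply Hartogs' lemma to \eqref{eq:support}. It shows that, locally uniformly, $\mathcal K_j(x)$ eventually lies in any given neighborhood of the disk with diameter $[0,2\alpha(x)/\rho_0]$. Therefore
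\[
 G_j(x,t)=F_j^{t/\alpha(x)}(x)\in U
\]
is eventually defined on each compact subset of $\mathcal D^*$. By Vitali's theorem it converges to a bounded holomorphic map $G$ that continues the local flow of $X$. This map extends to $\mathcal D$.

In the local coordinates $g_j(x)$, the map $z\mapsto z+t(k_j/\alpha)\mathbf e$ has determinant
\[
 1+t\,(V_j\log k_j-V_j\log\alpha)/\alpha,
\]
which tends to $1$ by \eqref{eq:div} and \eqref{eq:local}. By Hurwitz's theorem, $G(\cdot,t)$ is locally biholomorphic throughout $\mathcal D^*$. Each of its values is then a value of some $G_j(\cdot,t)$, so $G(\mathcal D^*)\subset U$. If $(x,t)\in\mathcal D$ and $\alpha(x)=0$, take a small closed disk $D$ through $x$ whose boundary misses $\{\alpha=0\}$. The disks $G(D,st)$, $0\le s\le1$, start in $U$, and their boundaries stay in a compact subset of $U$. Pseudoconvexity keeps them in $U$. Thus $G(\mathcal D)\subset U$, and the lift of $G$ to $\wU$ is the flow of $X$. In particular, $Z=iX$ is positive.

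The field $\rho X=\lim V_j/a_j$ is invariant under deck transformations. Each of them therefore multiplies $X$ by a positive meromorphic function, that is, by a positive constant. By Corollary~\ref{cor:descent}, $Z$ descends to $U$. Since $T_\tau=\exp(-\tau X)$, identity \eqref{eq:growth} follows from \eqref{eq:local} and \eqref{eq:measure}.
\end{proof}

\section{The non-flat points control the thick part}\label{sec:thick}

Write $U=S\times Y$ as in Theorem~\ref{thm:factor}, with $S\subset\C^d$ in its Harish-Chandra realization. Let $e^{\phi_S}$ be the density of its K\"ahler--Einstein volume, with $\phi_S=0$ if $d=0$. The function $e^{-\phi_S}$ is bounded, and it is integrable for that volume.

\begin{proposition}\label{prop:thick}
Suppose that $\dim Y>0$. For every compact set $Q\subset U$ there are $\eps>0$ and $C$ such that
\[
 \int_{\Gamma Q}We^{-\phi_S}\,dV\le C\int_{\Bad_\eps}\delta^{-p}\,dm.
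\]
\end{proposition}

\begin{proof}
Fix $y_*\in Y$, and let $\{y_i=\gamma_iy_*\}$ be a maximal $1$-separated subset of $\Gamma y_*$. Put $d_{ij}=d(y_i,y_j)$. The balls $B(y_i,1/2)$ are disjoint and congruent. By Bishop--Gromov comparison, there is $B=B(n)$ with $\sup_i\sum_je^{-Bd_{ij}}<\infty$. By Laplacian comparison, $r(y)=(1+d(y_*,y)^2)^{1/2}$ satisfies $\Delta r\le C(n)$ weakly. Enlarge $Q$ so that Proposition~\ref{prop:thin} holds with $A=n+BC(n)$. Choose $R$ with $Q\subset S\times B(y_*,R-1)$, and set
\[
 f_i=\sup_{S\times B(y_i,R)}W.
\]
These numbers are positive and bounded, and the integral to be estimated is at most $C\sum f_i$.

\smallskip
\underline{Dominant indices.}
Call $i$ \emph{dominant} if $f_l\le2f_ie^{Bd_{il}}$ for all $l$. Given $j$, choose $i$ with $f_ie^{-Bd_{ij}}\ge\frac12\sup_lf_le^{-Bd_{lj}}$. By the triangle inequality $i$ is dominant, and $f_j\le2f_ie^{-Bd_{ij}}$. Hence
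\begin{equation}\label{eq:dominant}
 \sum_jf_j\le C\sum_{i\text{ dominant}}f_i.
\end{equation}

For dominant $i$, choose $g_i\in H\gamma_i$ such that $W_i=f_i^{-1}W\circ g_i$ is at least $1/2$ somewhere in $\{0\}\times B(y_*,R)$. For every $h\in H$, the function $v=\log(W_i\circ h)-Br$ is bounded above and satisfies $\Delta v\ge-A$. Dominance gives $v\le\log2+BR$ on $\Gamma Q$. Proposition~\ref{prop:thin} therefore bounds $\log(W_i\circ h)$ by a locally integrable function that is independent of $i$ and $h$. The sub-mean inequality yields
\begin{equation}\label{eq:tube}
 W_i\le C(L)\quad\text{on }S\times L,\qquad\text{for every compact }L\subset Y.
\end{equation}

\smallskip
\underline{Dominant indices are not flat.}
We claim that there are $\eps>0$ and a compact set $Q'\subset U$ such that
\begin{equation}\label{eq:claim}
 \int_{Q'\cap g_i^{-1}\Bad_\eps}W_i\,dV\ge\eps\qquad\text{for all dominant }i.
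\end{equation}
Otherwise there is a sequence of dominant indices along which these integrals tend to zero for every $\eps$ and $Q'$. The functions $\log W_i$ are $\omega$-psh, are locally bounded above, and do not tend to $-\infty$ locally uniformly. So a subsequence of $W_i$ converges almost everywhere to some $W_\infty>0$, and all hypotheses of Proposition~\ref{prop:flow} hold.

By Theorem~\ref{thm:factor}, the resulting field $Z$ is a field on $S$, so $T_\tau$ does not change the $Y$-coordinate. On $S$ the Kobayashi and K\"ahler--Einstein metrics are equivalent. Hence $DT_\tau$ has bounded norm. Applying the Schwarz lemma to $t\mapsto\exp(tZ)s$ also gives
\[
 |DT_\tau Z(s)|=|Z(T_\tau s)|\le C/\tau.
\]
Thus $\Jac T_\tau=O(\tau^{-2})$ at every point where $Z\ne0$. Since $p<2$, identity \eqref{eq:growth} gives $W_\infty\circ T_\tau\to\infty$ almost everywhere as $\tau\to\infty$ through the integers. This contradicts \eqref{eq:tube} and proves the claim.

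By \eqref{eq:claim}, $\eps f_i\le\int_{g_iQ'\cap\Bad_\eps}\delta^{-p}dm$ for dominant $i$. The sets $g_iQ'$ lie in $S\times B(y_i,R')$ for a fixed $R'$, so they have bounded overlap. Now apply \eqref{eq:dominant}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Choose $p\in(1,2)$ with $\cdim\partial U<2n-p$, so that \eqref{eq:hyp} holds. Throughout this section we suppose, for a contradiction, that $\dim Y>0$.

\subsection{Localizing in the symmetric factor}

We need a part of $U$ that has a large boundary and lies over a compact subset of $S$. Let $\Phi:S\times Y\to U$ be the product map. Write $z=(z',z'')$ with $z'\in\C^d$, and let $\Phi'$ be the corresponding component of $\Phi$. After permuting coordinates, $J(y)=\det\partial_s\Phi'(0,y)$ is not identically zero. Note that $z_n$ is not among the coordinates $z'$.

The map $P(y)=(NJ(y),\Phi'(0,y))$ is bounded and holomorphic. Let $P_0=(J_0,c)$ be a point of largest norm in the closure of its image, with the constant $N$ so large that $J_0\ne0$. Regard the Hermitian product $L=(P_0-P,P_0)$ as a bounded holomorphic function on $U$. Then
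\[
 \ell:=\Re L\ge\tfrac12|P-P_0|^2,\qquad\inf\ell=0.
\]
Where $\ell$ is small, $|J|$ is bounded below and $\Phi'(0,y)$ is close to $c$. By Cauchy's estimates, there are $\ell_0,r_0,r_1>0$ such that $\{|s|\le r_0\}\subset S$, and $|\Phi'(s,y)-c|>2r_1$ whenever $|s|=r_0$ and $\ell(y)\le\ell_0$. Thus
\[
 O=\{|s|<r_0,\ \ell<\ell_0,\ |z'-c|<2r_1\}
\]
is open and closed in $\{z\in U:\ell<\ell_0,\ |z'-c|<2r_1\}$. Put
\[
 O_1=O\cap\{\ell<\ell_0/12,\ |z'-c|<r_1\}.
\]
If $d=0$, this simply means $\ell=0$ and $O=O_1=U$.

\begin{lemma}\label{lem:painleve}
We have $\int_{O_1}\delta^{-1}dm=\infty$.
\end{lemma}

\begin{proof}
The argument is modelled on Painlev\'e's removability theorem. Suppose that the integral is finite. On $O$, let $\xi$ be a product of smooth bump functions of $\ell$ and of $z'$, supported in $O_1$. Take the first factor equal to $1$ for $\ell\le\ell_0/24$, and the second equal to $1$ near $c$. Extended by zero, $\xi$ is smooth on $U$. Its derivative $\partial\xi/\partial\bar z_n$ is $O(1/\delta)$ and is supported in $O_1\cap\{\ell\ge\ell_0/24\}$.

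The Cauchy formula in $z_n$ gives $\int|f|\,dm\le C\int|\partial f/\partial\bar z_n|\,dm$ for Lipschitz functions with compact support in $U$. Apply it to
\[
 f=\xi e^{-kL}\min\{1,(\delta/r-1)_+\}.
\]
The derivative of the last factor contributes at most $C\int_{O_1\cap\{\delta<2r\}}\delta^{-1}dm$, which tends to zero with $r$. Hence $\int\xi e^{-k\ell}dm\le Ce^{-k\ell_0/24}$ for all $k$. This is impossible, since $\xi=1$ and $\ell<\ell_0/48$ on a nonempty open set.
\end{proof}

\subsection{A random walk toward the flat boundary}

Let $\pi(z,\cdot)$ be the density of the uniform probability measure on $B(z,\delta(z)/2)$.

\begin{lemma}\label{lem:step}
For $1<q<2$ there are $\eps>0$ and $\lambda<1$ such that
\[
 \int_{U\setminus\Bad_\eps}\delta(z)^{-q}\pi(z,w)\,dm(z)\le\lambda\,\delta(w)^{-q}\qquad(w\in U).
\]
\end{lemma}

\begin{proof}
In a half-space, one step multiplies the height by a nonconstant random factor $\vartheta>0$ of mean one. The corresponding integral equals $\mathbb E(\vartheta^{q-1})\,\delta(w)^{-q}$, and $\mathbb E(\vartheta^{q-1})<1$ by strict concavity. In $U$, only points $z\in B(w,\delta(w))$ with $2/3\le\delta(z)/\delta(w)\le2$ contribute. If one of them is $\eps$-flat, then on this ball $\delta$ is within $C\eps\delta(w)$ of the height function of a half-space. The constant therefore exceeds its half-space value by an amount that tends to zero with $\eps$.
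\end{proof}

\begin{proposition}\label{prop:walk}
Let $\chi$ be plurisubharmonic on $U$, with $\chi\le C\log(1/\delta)$. Then
\[
 \int_{O\cap\{\chi>\log\delta\}}\delta^{-q}\,dm=\infty\qquad\text{for every }q>1.
\]
\end{proposition}

\begin{proof}
Suppose that the integral is finite for some exponent greater than $1$. Take a smaller exponent $q\in(1,p)$, and let $\eps,\lambda$ be as in Lemma~\ref{lem:step}. By \eqref{eq:hyp}, the set
\[
 E=\Bad_\eps\cup(O\cap\{\chi>\log\delta\})\cup\{\delta>r_1\}
\]
satisfies $\int_E\delta^{-q}\log(1/\delta)\,dm<\infty$.

By Lemma~\ref{lem:painleve}, there are compact subsets of $O_1$ on which $\mu\delta^{-q}$ is a probability density, with $\mu>0$ arbitrarily small. Let $z_0$ have such a law, and let $(z_k)$ be the Markov chain with kernel $\pi$. It is a martingale. Let $\tau$ be the first time at which
\[
 z_k\in E,\qquad\text{or}\qquad\ell(z_k)\ge\ell_0/3,\qquad\text{or}\qquad|z_k'-c|\ge3r_1/2.
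\]
Harnack's inequality on complex lines gives $\ell\le3\ell(z)$ on $B(z,\delta(z)/2)$. For $k<\tau$, the ball $B(z_k,\delta(z_k)/2)$ thus lies in $\{\ell<\ell_0,\ |z'-c|<2r_1\}$. By connectedness and induction, $z_k\in O$ for all $k\le\tau$.

Lemma~\ref{lem:step} shows inductively that the law of $z_k$ on the event $\{k\le\tau\}$ has density at most $\mu\lambda^k\delta^{-q}$. Therefore
\begin{equation}\label{eq:occupation}
 \mathbb E\sum_{k\le\tau}\Bigl(\mathbf 1_E(z_k)\log\frac1{\delta(z_k)}+\delta(z_k)^2\Bigr)\le C\mu.
\end{equation}
In particular, the first stopping condition occurs with probability $O(\mu)$. So does the third, by Doob's $L^2$ inequality. The second has probability at most $1/4$, because $\ell(z_k)$ is a nonnegative martingale that starts below $\ell_0/12$. Fix $\mu$ so small that $\mathbb P(\tau=\infty)\ge1/2$. By \eqref{eq:occupation}, $\delta(z_k)\to0$ almost surely on this event.

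On $O\setminus E$ we have $\chi\le\log\delta<0$. The sub-mean inequality and \eqref{eq:occupation} now give
\[
 -\infty<\mathbb E\chi(z_0)\le\mathbb E\chi(z_{k\wedge\tau})
 \le C+\mathbb E\bigl(\mathbf 1_{\{\tau>k\}}\log\delta(z_k)\bigr)\longrightarrow-\infty,
\]
a contradiction.
\end{proof}

\subsection{Passing to the thin part}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $W'=We^{-\phi_S}$ is bounded and continuous, and $\ddb\log W'\ge-2\omega$. The same three properties hold for each finite partial sum $\Sigma_N$ of the series
\[
 \Sigma=\sum_{\gamma\in\Gamma}W'\circ\gamma.
\]
Proposition~\ref{prop:thick} and \eqref{eq:hyp} make $\Sigma$ locally integrable. Since each $\Sigma_Ne^{2\phi}$ is plurisubharmonic, $\Sigma$ is locally bounded.

Choose $t>0$ so small that $q=p-(2n+1)t>1$. Apply Proposition~\ref{prop:thin}, with $A=2n/t$, to the functions $t^{-1}\log\Sigma_N$. We obtain an invariant $\omega$-psh function $\psi$ with $\Sigma e^{t\psi}\le C$ almost everywhere. Hence
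\[
 \int_UW'e^{t\psi}\,dV=\int_M\Sigma e^{t\psi}\,dV\le C\Vol(M)<\infty.
\]
Since $\phi_S$ is bounded on $O$, this gives $\int_O\delta^{-p}e^{t\psi}dm<\infty$.

Put $\chi=\psi+\phi$. By \eqref{eq:my}, $\chi\le C\log(1/\delta)$ on $U$, and $e^\psi\ge c\,\delta^{2n+1}$ wherever $\chi>\log\delta$. Thus $\delta^{-q}$ is integrable over $O\cap\{\chi>\log\delta\}$, contrary to Proposition~\ref{prop:walk}. We conclude that $\dim Y=0$, so that $U$ is biholomorphic to $S$.
\end{proof}

\begin{rem*}
The factor $e^{t\psi}$ costs a small power of $\delta$. This is why the argument does not reach $p=1$, which corresponds to corner dimension $2n-1$.
\end{rem*}

\section{Examples and proof of Theorem~\ref{thm:sharp}}\label{sec:examples}

\subsection{Boundaries with few corners}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
We check in each case that $\cdim\partial U<2n-1$.

In the first case, work in one of finitely many graph charts. If $\beta(\zeta,r)>\eps$ at $\zeta=(x,f(x))$, then $f$ is not within $\eps r$ of an affine function on $B(x,2r)$. As $f$ is Lipschitz, Poincar\'e's inequality bounds the mean oscillation of $\nabla f$ on that ball from below by some $c_\eps>0$. Summing over a maximal $r$-separated set of such points gives
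\[
 N_\eps(r)\,r^{2n-1}\le C_\eps\sup_{|h|\le4r}\int|\nabla f(x+h)-\nabla f(x)|\,dx\le C_\eps r^a.
\]
Thus $\cdim\partial U\le2n-1-a$. The gradient of a convex function has locally bounded variation, so convex domains satisfy the hypothesis with $a=1$.

In the second case, $N_\eps(r)=0$ for small $r$.

In the third case, $\partial U$ is a $C^2$ hypersurface outside a closed subanalytic set $A$ of dimension at most $2n-2$, which we may take to be nonempty. The globally subanalytic function $\sup_{r<1}\beta(\zeta,r)/r$ is locally bounded off $A$. By \L ojasiewicz's inequality it is at most $C\dist(\zeta,A)^{-N}$ for some $N\ge1$. So $\beta(\zeta,r)>\eps$ forces $\dist(\zeta,A)\le t:=(Cr/\eps)^{1/N}$. The standard covering bounds for subanalytic families~\cite{YC04} cover this neighborhood of $A$ by $Ct^{2-2n}$ balls of radius $t$. They cover the part of $\partial U$ in each such ball by $C(t/r)^{2n-1}$ balls of radius $r$. Hence $\cdim\partial U\le2n-1-1/N$.
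\end{proof}

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $\sigma=s-2n+2>1$. Let $F$ be a torsion-free cocompact Fuchsian group acting on $\D$, and let $a,b,o\in\D$ lie in distinct orbits. The map $g(z)=b+r^2/(z-a)$ pairs the circles of radius $r$ about $a$ and $b$. For small $r$, Klein's combination theorem~\cite{Mas88} shows that $G=F*\langle g\rangle$ is convex cocompact. It has an invariant component $D\subset\D$, whose boundary is the limit set and whose quotient is the closed surface obtained by adding a handle to $F\quot\D$. The domain $D$ is not simply connected.

Write an element of $G$ without cancellation as $f_0g^{\pm1}f_1\cdots g^{\pm1}f_k$, with $f_i\in F$, and differentiate it at $o$. Each letter $g^{\pm1}$ is evaluated at a definite distance from its pole, so it contributes a factor $O(r^2)$. Each $f_i$ is evaluated in a fixed compact set $Q\subset\D$, and $\sum_{f\in F}\sup_Q|f'|^\sigma<\infty$. Therefore
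\[
 \sum_{\gamma\in G}|\gamma'(o)|^\sigma\le C\sum_{k\ge0}(Cr^{2\sigma})^k<\infty
\]
for small $r$. The limit set of a convex cocompact group is Ahlfors regular, of dimension equal to the critical exponent~\cite{Sul79}. So $\partial D$ has Minkowski dimension at most $\sigma$.

The domain $U=D\times\D^{n-1}$ is pseudoconvex and has a compact quotient. Its boundary has Minkowski dimension at most $s$, and hence $\cdim\partial U\le s$. It is not simply connected, so it is not biholomorphic to a bounded symmetric domain.
\end{proof}

\end{document}
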